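\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\gep}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Tm}{T_{\rm mix}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Asymmetric Ginzburg--Landau model on the circle]
{The Totally Asymmetric Ginzburg--Landau Model on the Circle has Mixing Exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the asymmetric Ginzburg--Landau model, a system of $N$ interacting diffusions on the discrete circle whose sum is conserved. In the totally asymmetric case, for uniformly convex potentials with a non-degenerate third derivative of constant sign, we prove that the total variation mixing time lies between $cN^{3/2}$ and $N^{3/2}(\log N)^2$. This confirms a conjecture of Jara for a family of models with no known exact solution. For every asymmetry and every uniformly convex potential such that the macroscopic current has non-zero curvature, we show that the mixing time is at most $N^{7/4}\log N$. The proof adapts the area martingale argument that Lacoin introduced for the symmetric exclusion process.
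\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Ginzburg--Landau model is a standard microscopic model for the transport of a conserved quantity. Its symmetric version is a classical testing ground for hydrodynamic limits \cite{GPV}. Its asymmetric version is expected to belong to the Kardar--Parisi--Zhang (KPZ) class, and it converges to the KPZ equation when the asymmetry is weak \cite{DGP}. One prediction attached to this class is that a driven system of size $N$ relaxes in time $N^{3/2}$, much faster than by diffusion. We examine this prediction in terms of the total variation mixing time.

\subsection{The process}

Let $V:\bbR\to\bbR$ be a smooth function such that
\begin{equation}\label{H1}
0<a\le V''\le b<\infty ,
\end{equation}
and set $F:=V'$. We fix a density $\rho\in\bbR$ and an asymmetry $p\in[0,1]$. With $\bbZ_N:=\bbZ/N\bbZ$, the state space is
$$\Omega:=\Big\{\eta\in\bbR^{\bbZ_N}\ :\ \sum_x\eta(x)=\rho N\Big\}.$$
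Given independent Brownian motions $(B_x)_{x\in\bbZ_N}$, the process solves
\begin{equation}\label{model}
\dd\eta_t(x)=\big[pF(\eta_t(x-1))+(1-p)F(\eta_t(x+1))-F(\eta_t(x))\big]\dd t+\dd B_{x-1}-\dd B_x .
\end{equation}
It is symmetric for $p=1/2$ and totally asymmetric for $p=1$. For every $p$, the invariant law is the probability $\mu=\mu_\rho$ on $\Omega$ with density proportional to $\exp(-\sum_xV(\eta(x)))$.

Let $\lambda(\rho)$ be the value of $\lambda$ for which the probability density proportional to $e^{\lambda u-V(u)}$ has mean $\rho$. The macroscopic current is
$$j(\rho):=(2p-1)\lambda(\rho).$$

Write $P^\eta_t$ for the law at time $t$ of the process started from $\eta$. Since $\Omega$ is unbounded, the initial condition has to be restricted. We set
\begin{equation}
d(t):=\sup\Big\{\|P_t^\eta-\mu\|_{TV}\ :\ \eta\in\Omega,\ \max_x|\eta(x)|\le\sqrt N\Big\}
\end{equation}
and $\Tm(\gep):=\inf\{t:d(t)\le\gep\}$. The supremum covers all bounded density profiles, as well as typical equilibrium configurations.

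\medskip

Let us review what is known. The symmetric dynamics satisfies a logarithmic Sobolev inequality with a constant of order $N^2$ (see \cite{LPY}). Entropy dissipation does not depend on $p$, so this gives a bound of order $N^2\log N$ for every $p$. To our knowledge no better bound was available for \eqref{model}.

For the symmetric exclusion process on the circle, the mixing time and the cutoff window were found by Lacoin \cite{Lac}; see \cite{HKS} for cutoff on other graphs. For the asymmetric exclusion process, Fill \cite{Fill} proved a bound of order $N^3$, while the Bethe ansatz predicts a spectral gap of order $N^{-3/2}$ \cite{GS}. Schmid and Sly \cite{SS} proved that the totally asymmetric exclusion process at positive density mixes in time of order $N^{3/2}$. Scaling limits on this time scale are obtained in \cite{BL,ACS}. All these results on the scale $N^{3/2}$ rest on exact solvability.

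The exponent is believed to be universal. A conjecture of Jara, recorded in \cite[Section 1.4]{SS}, says that a conservative system on the circle with local interactions and with $j''(\rho)\neq0$ mixes in time $N^{3/2}$, up to possible polylogarithmic factors. For some non-solvable systems on the infinite line, KPZ exponents of \emph{equilibrium fluctuations} were obtained under convexity assumptions on the microscopic current: see \cite{BKS} for zero-range processes and \cite{LNS} for interacting diffusions with potentials of exponential type. These works do not address mixing.

\subsection{The main result}

Our main result proves the statement of Jara's conjecture for the totally asymmetric model, when the microscopic current $F$ is strictly convex or strictly concave. More precisely, we assume that
\begin{equation}\label{H2}
V'''\text{ does not vanish}\qquad\text{and}\qquad\liminf_{|u|\to\infty}u^{-2}\log|V'''(u)|\ge0 .
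\end{equation}
For instance, $V''(u)=2+\tanh u$ satisfies \eqref{H1} and \eqref{H2}.

\begin{theorem}\label{main}
Assume \eqref{H1}, \eqref{H2} and $p=1$. For every $\rho\in\bbR$,
\begin{align}
\lim_{s\to0}\liminf_{N\to\infty}d(sN^{3/2})&=1,\label{lower}\\
\lim_{N\to\infty}d\big(N^{3/2}(\log N)^2\big)&=0.\label{upper}
\end{align}
Hence, for every $\gep\in(0,1)$ and all large $N$,
$$c(\gep)N^{3/2}\le\Tm(\gep)\le N^{3/2}(\log N)^2 .$$
\end{theorem}

If we keep only the hypothesis that appears in the conjecture, mixing is still faster than diffusive by a power of $N$.

\begin{theorem}\label{second}
Assume \eqref{H1}. If $p\in[0,1]$ and $\rho\in\bbR$ are such that $j''(\rho)\ne0$, then
$$\lim_{N\to\infty}d(N^{7/4}\log N)=0 .$$
\end{theorem}

\begin{rem}
Some nonlinearity is necessary. For quadratic $V$ the system is linear and its slowest Fourier mode decays at a rate of order $N^{-2}$, whatever the value of $p$.
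\end{rem}

\begin{rem}
We do not prove Jara's conjecture in full generality. Our conserved quantity is real valued, and we reach the exponent $3/2$ only under the assumptions of Theorem \ref{main}. We also do not decide whether the logarithm in \eqref{upper} can be removed, or whether there is a cutoff.
\end{rem}

\subsection{The area argument for the symmetric exclusion}

The plan of our upper bound comes from \cite{Lac}, where the configuration is encoded by an interface and the proof has two steps. First, the oscillation of the interface is brought down to its equilibrium size $\sqrt N$. Second, the interface is framed between two vertical translates of a stationary one. The area between the two frames is a non-negative martingale, and a lower bound on its bracket forces the frames to merge. A related use of an $L^1$ martingale for stochastic heat equations is due to Mueller \cite{Mue}.

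\subsection{Differences between the symmetric and the asymmetric case}

With a drift, the area is no longer a martingale, and the mean profile obeys no closed equation. We deal with this in three ways.

First, we add a corrector to the area, so that it becomes a martingale with a constant drift. Such correctors are classical; for the periodic KPZ equation they are used in \cite{GK,DGK}. By comparing corrected areas at three densities we turn the condition $j''\ne0$ into a bound on the oscillation. The comparison uses a maximum principle in the spirit of the lap number \cite{Mat}.

Second, we show that the bracket of the corrected area reaches order $N$ in time about $N^{3/2}$, whereas the martingale part of the plain area needs time $N^2$. This is where the exponent $3/2$ enters the coupling. The proof plays the forward dynamics against its time reversal, an idea reminiscent of \cite{LZ}.

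Third, we push the upper frame along the gradient of the corrected area, instead of driving the two frames with independent noises. This is a coupling by change of measure in the sense of \cite{ATW}; a different perturbation of the noise is used in \cite{SS}. To transfer the push to the framed interface we show that a soft maximum of two solutions is a supersolution. This property plays the role of the convexity assumptions of \cite{BKS,LNS}.

\subsection{Organization of the paper}

Section \ref{sec:interface} introduces the interface and the comparison tools. The lower bound is proved in Section \ref{sec:lower}. Section \ref{sec:upper} splits the upper bound into two steps, which are carried out in Sections \ref{sec:fluct} and \ref{sec:coupling}. The latter also contains the proof of Theorem \ref{second}. The bracket is estimated in Section \ref{sec:bracket}, and two equilibrium estimates are proved in the appendix.

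Throughout, $N$ is large, and $c,C$ are positive constants which depend only on $V,p,\rho$ unless stated otherwise.

\section{The interface representation}\label{sec:interface}

\subsection{Height functions}

For $\sigma\in\bbR$, the height functions of slope $\sigma$ are the elements of
$$\cH_\sigma:=\{h:\bbZ\to\bbR\ :\ h(x+N)=h(x)-\sigma N\ \text{ for all }x\}.$$
For $h\in\cH_\sigma$, the functions $\nabla h(x):=h(x-1)-h(x)$ and $\hat h(x):=h(x)+\sigma x$ are $N$-periodic. We set
$$\av h:=\frac1N\sum_{x=1}^N\hat h(x),\qquad\osc(h):=\max\hat h-\min\hat h .$$
Slopes add when functions are added, and $\osc$ is subadditive. It depends only on $\nabla h$. Note that
\begin{equation}\label{signed}
\osc(h)\le|\sigma|N\quad\text{if $h\in\cH_\sigma$ and $\nabla h$ has constant sign.}
\end{equation}

We extend $B_x$ periodically to $x\in\bbZ$. A \emph{solution} is a process in some $\cH_\sigma$ such that
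\begin{equation}\label{height}
\begin{gathered}
\dd h_t(x)=\cD h_t(x)\dd t+\dd B_x,\\
\cD h(x):=pF(\nabla h(x))-(1-p)F(\nabla h(x+1)).
\end{gathered}
\end{equation}
Then $\nabla h_t$ solves \eqref{model} at density $\sigma$, and we write $P_t^h$ for $P_t^{\nabla h}$. All solutions are driven by the same $B$. A process $U$ is a \emph{supersolution} if $U-B$ is absolutely continuous in time and $\partial_t(U-B)\ge\cD U$.

Since $F$ is increasing and Lipschitz, Gronwall's lemma applied to the positive part of a difference gives the following pathwise comparison principles.
\begin{itemize}
\item[(a)] If $h$ is a solution, $U$ is a supersolution with the same slope and $h_0\le U_0$, then $h_t\le U_t$. The same holds if one adds to the drift at $x$ a bounded, time-dependent, uniformly Lipschitz function of the height at $x$.
\item[(b)] If $h,h'$ are solutions and $\nabla h_0\le\nabla h'_0$, then $\nabla h_t\le\nabla h'_t$.
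\end{itemize}
Adding a constant to a solution gives a solution. Hence, for two solutions with the same slope, $\max(h_t-h'_t)$ is non-increasing and $\min(h_t-h'_t)$ is non-decreasing.

The \emph{flat} solution $f^\sigma$ starts from $f^\sigma_0(x)=-\sigma x$. A solution $\zeta$ is \emph{stationary} if $\nabla\zeta_0$ has law $\mu_\sigma$ and $\zeta_0$ is independent of $B$. In that case
$$\bbE[\av{\zeta_t}-\av{\zeta_0}]=v(\sigma)t,\qquad v(\sigma):=(2p-1)\mu_\sigma[F(\eta(0))].$$

The generator of \eqref{model} is the sum of its value for $p=1/2$, which is symmetric in $L^2(\mu)$, and of the vector field
$$(p-\tfrac12)\sum_x[F(\eta(x-1))-F(\eta(x+1))]\partial_{\eta(x)} .$$
This field is divergence free, preserves $\sum_xV(\eta(x))$, and changes sign under the reflection $x\mapsto-x$. So at equilibrium
\begin{equation}\label{reversal}
(\eta_{T-t}(x))_{t\le T,\,x\in\bbZ_N}\ \text{ has the same law as }\ (\eta_t(-x))_{t\le T,\,x\in\bbZ_N}.
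\end{equation}

\subsection{Equilibrium estimates}

The next two lemmas are proved in the appendix.

\begin{lemma}\label{equil}
There are constants $C,C_0$ such that the following holds with $\ell:=C_0\sqrt{\log N}$. For every $\sigma\in\bbR$, a stationary solution of slope $\sigma$ satisfies $\bbE[\osc(\zeta_0)]\le C\sqrt N$ and, with probability at least $1-N^{-10}$,
\begin{equation}\label{good}
\forall t\le N^2,\qquad\max_x|\nabla\zeta_t(x)-\sigma|\le\ell\quad\text{and}\quad\osc(\zeta_t)\le\ell\sqrt N .
\end{equation}
\end{lemma}

\begin{lemma}\label{current}
As $N\to\infty$, $v''$ converges to $j''$ locally uniformly. If $V'''>0$, then $\lambda''>0$.
\end{lemma}

Let $h$ be a solution with deterministic initial condition in $\cH_\sigma$. Comparing it with a stationary solution such that $\av{\zeta_0}=\av{h_0}$ gives, for all $t$,
\begin{equation}\label{mean}
\begin{split}
\bbE[\osc(h_t)]&\le\osc(h_0)+C\sqrt N,\\
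\big|\bbE\av{h_t}-\av{h_0}-v(\sigma)t\big|&\le\osc(h_0)+C\sqrt N .
\end{split}
\end{equation}
We can also apply (b) with stationary solutions of slopes $\pm(\max|\nabla h_0|+\ell)$. Hence, with probability $1-O(N^{-10})$,
\begin{equation}\label{allt}
\forall t\le N^2,\qquad\osc(h_t)\le\osc(h_0)+2\ell\sqrt N,\quad\max|\nabla h_t|\le\max|\nabla h_0|+2\ell .
\end{equation}

Replacing $(\eta,V(u),\rho)$ by $(-\eta,V(-u),-\rho)$ changes the signs of $V'''$ and $j''$. We therefore assume that $V'''>0$ in Theorem \ref{main}, and that $j''(\rho)>0$ in both theorems. By Lemma \ref{current} there is $\delta_0\in(0,1]$ such that
\begin{equation}\label{curv}
c\le v''\le C\quad\text{on }[\rho-2\delta_0,\rho+2\delta_0].
\end{equation}
When no slope is indicated, $v$ stands for $v(\rho)$.

\subsection{Consequences of convexity}\label{sec:convex}

In this subsection we work under the assumptions of Theorem \ref{main}, so that $\cD h=F(\nabla h)$ with $F$ convex. In particular an average of solutions, possibly with different slopes, is a supersolution.

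\begin{lemma}\label{jensen}
For all $h_0\in\cH_\rho$ and $t\ge0$, we have $\bbE\av{h_t}\ge\av{h_0}+vt-C\sqrt N$.
\end{lemma}

\begin{proof}
Consider the $N$ solutions whose initial conditions are obtained by rotating $\hat h_0$. Their average is a supersolution started from $f^\rho_0+\av{h_0}$, so it lies above $f^\rho_t+\av{h_0}$. By rotation invariance, each of them has expected mean height $\bbE\av{h_t}$. We conclude with \eqref{mean} for $f^\rho$.
\end{proof}

Set $\theta:=N^{-1/4}$ and $I:=[-3\ell,3\ell]$. By \eqref{H1} and \eqref{H2},
\begin{equation}\label{logconvex}
F''\ge\theta F'\quad\text{on }I .
\end{equation}
We call a process \emph{tame} if its gradient stays in $I$ over the time interval under consideration. By \eqref{allt}, a solution with $\max|\nabla h_0|\le|\rho|+1$ is tame on $[0,N^2]$ with probability $1-o(1)$.

\begin{lemma}\label{compose}
Let $\Lambda\in C^2(\bbR)$ satisfy $0<\Lambda'<1$ and $\Lambda''\le\theta\Lambda'(1-\Lambda')$. Let $h,k$ be height functions with gradients in $I$. Set $U:=h+\Lambda(k-h)$ and $w:=\Lambda'(k-h)$. Then $\nabla U$ takes values in $I$ and, at every site,
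\begin{equation}\label{super}
F(\nabla U)\le(1-w)F(\nabla h)+wF(\nabla k).
\end{equation}
In particular, if $h$ and $k$ are tame supersolutions, then so is $U$.
\end{lemma}

\begin{proof}
Fix $x$, and write $u_0=\nabla h(x)$, $u_1=\nabla k(x)$, $s=k(x)-h(x)$ and $w=\Lambda'(s)$. Then
$$\nabla U(x)=u_0+\Lambda(s+u_1-u_0)-\Lambda(s),$$
which lies between $u_0$ and $u_1$. The derivative of $\log(\Lambda'/(1-\Lambda'))$ is at most $\theta$. So $\Lambda'(s+r)$ is at most $we^{\theta r}/(1-w+we^{\theta r})$ for $r>0$, and at least this quantity for $r<0$. Integrating from $0$ to $u_1-u_0$ gives
$$\nabla U(x)\le\theta^{-1}\log\big((1-w)e^{\theta u_0}+we^{\theta u_1}\big).$$
By \eqref{logconvex}, the increasing function $z\mapsto F(\theta^{-1}\log z)$ is convex on $e^{\theta I}$, and \eqref{super} follows. For the last claim, the noise cancels in $k-h$, so that
$$\partial_t(U-B)=(1-w)\,\partial_t(h-B)+w\,\partial_t(k-B).\qedhere$$
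\end{proof}

The main example is
\begin{equation}\label{softplus}
\Lambda_*(s):=\theta^{-1}\log(1+e^{\theta s}),
\end{equation}
for which $U=\theta^{-1}\log(e^{\theta h}+e^{\theta k})$ is a soft maximum of $h$ and $k$.

\section{Lower bound on the mixing time}\label{sec:lower}

\subsection{The statement}

For $A\ge1$, let $g$ be the solution started from
\begin{equation}\label{cosine}
g_0(x):=-\rho x+A\sqrt N\cos(2\pi x/N).
\end{equation}
We show that the wave survives for a time of order $N^{3/2}$.

\begin{proposition}\label{persist}
Under the assumptions of Theorem \ref{main}, there is $C$ such that for every fixed $A\ge1$ and $t=A^{-2}N^{3/2}$,
$$\bbP\big[\osc(g_t)<A\sqrt N/2\big]\le C/A+o(1).$$
\end{proposition}

By Lemma \ref{equil}, the event $\{\osc\ge A\sqrt N/2\}$ has equilibrium probability at most $C/A$. The proposition thus gives $\liminf_N d(A^{-2}N^{3/2})\ge1-C/A$. Since $d$ is non-increasing, this implies \eqref{lower}.

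\subsection{Proof of Proposition \ref{persist}}

Set $\delta:=4\pi A/\sqrt N$, $f^\pm:=f^{\rho\pm\delta}$ and $\alpha:=(f^++f^-)/2$. The function
$$\Lambda(s):=\frac s2+A\sqrt N\cos\Big(\frac{\pi s}{\delta N}\Big)$$
satisfies $\Lambda'\in[1/4,3/4]$ and $\Lambda''\le\pi/(4\delta N)=o(\theta)$, so Lemma \ref{compose} applies to it. The process $U:=f^++\Lambda(f^--f^+)$ has slope $\rho$ and starts from $g_0$. Therefore $g_t\le U_t$ whenever $f^+$ and $f^-$ are tame.

The function $f^-_t(x)-f^+_t(x)-2\delta x$ differs from its value at $0$ by at most $\osc(f^+_t)+\osc(f_t^-)$. Hence there is a random phase $\phi$ such that, with probability $1-o(1)$,
\begin{equation}\label{barrier}
\forall x,\qquad\hat g_t(x)\le Y+A\sqrt N\cos(2\pi x/N+\phi),
\end{equation}
where
$$Y:=\max\hat\alpha_t+\tfrac14\big(\osc(f^+_t)+\osc(f^-_t)\big).$$

By \eqref{mean} and \eqref{curv}, $\bbE Y\le vt+C\delta^2t+C\sqrt N$, and $\delta^2t=16\pi^2\sqrt N$. With Lemma \ref{jensen} we obtain
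$$\bbE[Y-\av{g_t}]\le C\sqrt N,$$
where $C$ does not depend on $A$. Averaging \eqref{barrier} over $x$ shows that $Y-\av{g_t}\ge0$ with probability $1-o(1)$. Moreover $Y-\av{g_t}\ge-A\sqrt N$ always holds, because $g_t\le f^\rho_t+A\sqrt N\le\alpha_t+A\sqrt N$. Markov's inequality now gives
$$\bbP\big[Y-\av{g_t}>A\sqrt N/4\big]\le C/A+o(1).$$
Outside this event, \eqref{barrier} yields
$$\osc(g_t)\ge\av{g_t}-\min\hat g_t\ge A\sqrt N\big(\cos(\pi/N)-\tfrac14\big)\ge A\sqrt N/2 .$$
This proves the proposition. \qed

\section{Upper bound on the mixing time}\label{sec:upper}

\subsection{Decomposition of the proof}

We use the two times
$$T_0:=N^{3/2}(\log N)^{2/3},\qquad T_1:=\tfrac12N^{3/2}(\log N)^2 .$$
The first step brings the oscillation down to its equilibrium size. It requires neither $p=1$ nor \eqref{H2}.

\begin{proposition}\label{fluct}
Assume \eqref{H1} and $j''(\rho)>0$. Uniformly in $r>0$ and in $h_0\in\cH_\rho$ with $\osc(h_0)\le2N^{3/2}$,
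$$\bbP\big[\osc(h_{T_0})>r\sqrt N\big]\le C/r+o(1).$$
\end{proposition}

The second step couples an interface of small oscillation with equilibrium.

\begin{proposition}\label{couple}
Under the assumptions of Theorem \ref{main},
$$\lim_{N\to\infty}\sup\big\{\|P^h_{T_1+1}-\mu\|_{TV}\ :\ h\in\cH_\rho,\ \osc(h)\le\ell\sqrt N\big\}=0 .$$
\end{proposition}

\begin{proof}[Proof of \eqref{upper}]
If $\max|\nabla h_0|\le\sqrt N$, then $\osc(h_0)\le2N^{3/2}$. Apply Proposition \ref{fluct} with $r=\ell$, the Markov property at time $T_0$, and Proposition \ref{couple}. This gives $d(T_0+T_1+1)\to0$, and $T_0+T_1+1\le N^{3/2}(\log N)^2$.
\end{proof}

\section{Proof of Proposition \ref{fluct}}\label{sec:fluct}

\subsection{The corrected area}

The area between two interfaces with the same slope is $N(\av h-\av{h'})$. We replace $\av h$ by a functional with constant drift. We identify $\cH_\sigma$ with $\bbR^N$ through the coordinates $h(1),\dots,h(N)$.

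\begin{lemma}\label{corrector}
For every $\sigma$ there is a smooth function $\Phi:\cH_\sigma\to\bbR$ with the following properties.
\begin{itemize}
\item[(i)] $\min(h-h')\le\Phi(h)-\Phi(h')\le\max(h-h')$. In particular, the partial derivatives $G_x:=\partial\Phi/\partial h(x)$ are non-negative and sum to one.
\item[(ii)] $|\Phi(h)-\av h|\le\osc(h)+C\sqrt N$. Under the assumptions of Theorem \ref{main} and for $\sigma=\rho$, we also have $\Phi(h)\ge\av h-C\sqrt N$.
\item[(iii)] Along solutions, $\dd\Phi(h_t)=v(\sigma)\dd t+\sum_{x=1}^NG_x(h_t)\dd B_x$.
\end{itemize}
\end{lemma}

\begin{proof}
The difference $\psi$ of any two solutions satisfies
\begin{equation}\label{linear}
\partial_t\psi(x)=p\,a_x[\psi(x-1)-\psi(x)]+(1-p)\,a_{x+1}[\psi(x+1)-\psi(x)],
\end{equation}
with random, time-dependent coefficients $a_x\in[a,b]$. If the slopes agree, $\psi$ is periodic. It is then multiplied, in each unit of time, by a stochastic matrix whose entries are bounded below by some $c_N>0$. So $\psi_t$ converges to a constant and stays within its initial range. Taking one of the two solutions stationary, we see that
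$$\Phi(h_0):=\lim_{t\to\infty}\big(\bbE\av{h_t}-v(\sigma)t\big)$$
exists. Property (i) follows from the comparison principle, and (ii) from \eqref{mean} and Lemma \ref{jensen}.

By the Markov property and dominated convergence, $\Phi(h_t)-v(\sigma)t$ is a martingale. On a ball of $\bbR^N$, consider the Dirichlet problem for the equation
$$\sum_{x=1}^N\Big(\frac12\frac{\partial^2\Psi}{\partial h(x)^2}+\cD h(x)\frac{\partial\Psi}{\partial h(x)}\Big)=v(\sigma),$$
with the continuous boundary values $\Phi$. The operator is uniformly elliptic with smooth coefficients, so the solution is smooth in the interior. Optional stopping shows that it equals $\Phi$. Hence $\Phi$ is smooth, and (iii) is It\^o's formula.
\end{proof}

\subsection{Ordering the gradients}

Fix $\delta\in(0,\delta_0]$ and a solution $h$ of slope $\rho$. Write $f^1:=f^{\rho+\delta}$ and $f^2:=f^{\rho+2\delta}$, and consider the periodic function
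$$D_t:=f^2_t-2f^1_t+h_t .$$
By \eqref{curv}, it grows on average at a speed of order $\delta^2$. The next lemma, which is deterministic, says that it cannot grow much before the gradients of $h$ and $f^2$ become ordered.

\begin{lemma}\label{order}
If $\min D_t>\max\hat h_0+\osc(h_0)$, then $\nabla h_t\le\nabla f^2_t$.
\end{lemma}

\begin{proof}
Let $\psi^i:=f^i-h$ for $i=1,2$. These functions tend to $\mp\infty$ as $x\to\pm\infty$. Define
$$w_x:=\nabla h(x)-\nabla f^2(x)=\psi^2(x)-\psi^2(x-1),$$
$$m_x:=\min_{y\le x}\psi^1(y),\qquad M_x:=\max_{y\ge x}\psi^2(y),\qquad\Theta_x:=2m_x-M_x .$$
Both $w$ and $\Theta$ are periodic in $x$ and locally Lipschitz in time.

Suppose that $w_x>0$ at some time. Since $\nabla f^1\le\nabla f^2$, we have $\psi^i(x-1)<\psi^i(x)$ for both values of $i$. This has two consequences. First, $m_x=m_{x-1}$ and $M_x=M_{x-1}$, so that $\Theta_x=\Theta_{x-1}$. Second, every point realizing $m_x$ is a local minimum of $\psi^1$, and every point realizing $M_x$ is a local maximum of $\psi^2$. By \eqref{linear}, we get $\partial_t\Theta_x\ge0$ at almost every such time. At these times \eqref{model} also gives
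$$\partial_tw_x\le b\,(w_{x-1})_++b\,(w_{x+1})_+ .$$

Let $\Theta_*$ be the minimum of $\Theta$ at time $0$, and set $z_x:=(w_x)_+(\Theta_*-\Theta_x)_+$. The observations above show that, for almost every time,
$$\partial_tz_x\le b\,(z_{x-1}+z_{x+1}).$$
As $z$ vanishes initially, it vanishes at all times. Therefore, if $w_x>0$ at time $t$,
$$\Theta_*\le\Theta_x\le2\psi^1_t(x)-\psi^2_t(x)=-D_t(x).$$
At time $0$ we have $\psi^i(y)=-i\delta y-\hat h_0(y)$. Hence $m_x\ge-\delta x-\max\hat h_0$ and $M_x\le-2\delta x-\min\hat h_0$, which gives $\Theta_*\ge-\max\hat h_0-\osc(h_0)$. Under the hypothesis of the lemma, no site can thus have $w_x>0$ at time $t$.
\end{proof}

\begin{lemma}\label{ordertime}
Let $H\ge\ell\sqrt N$, $\osc(h_0)\le H$ and $t\le N^2$. With probability at least $1-CH/(\delta^2t)-CN^{-10}$, we have $\nabla h_t\le\nabla f^2_t$, and hence
$$\osc(h_t-f^2_t)\le2\delta N .$$
\end{lemma}

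\begin{proof}
We may assume that $\av{h_0}=0$. Set
$$\Delta_s:=\Phi(f^2_s)-2\Phi(f^1_s)+\Phi(h_s),$$
where each $\Phi$ corresponds to the slope of its argument. By Lemma \ref{corrector}(iii), $\Delta_s-\gamma s$ is a continuous martingale, where by \eqref{curv}
$$\gamma:=v(\rho+2\delta)-2v(\rho+\delta)+v(\rho)\ge c\delta^2 .$$
By Lemma \ref{corrector}(ii) there is $C_1$ such that $|\Delta_0|\le C_1H$ and such that, when \eqref{allt} holds for the three solutions, $|D_s(x)-\Delta_s|\le C_1H$ for all $x$ and all $s\le N^2$.

Let $\tau$ be the hitting time of $(C_1+3)H$ by $\Delta$. Optional stopping gives $\gamma\,\bbE[\tau\wedge t]\le(2C_1+3)H$, so $\bbP[\tau>t]\le CH/(\delta^2t)$. If $\tau\le t$ and \eqref{allt} holds, then $\min D_\tau\ge3H$. By Lemma \ref{order} the gradients are ordered at time $\tau$, and they remain so afterwards. The last claim follows from \eqref{signed}.
\end{proof}

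\subsection{Multi-scale analysis}

Let $H_i:=2^{i+3}\ell\sqrt N$, and let $J$ be the largest index with $H_J\le\delta_0N$. Take $\delta=H_i/(4N)$ in Lemma \ref{ordertime}, with $0\le i\le J$, and use \eqref{allt} for $f^2$. If $\osc(h_0)\le H$, we find that
$$\osc(h_t)\le H_i/2+2\ell\sqrt N\le H_i$$
except with probability $CHN^2/(H_i^2t)+CN^{-10}$. We apply this repeatedly, using the Markov property and restarting the flat solutions at each stage.

In the first stage we take $H=2N^{3/2}$, $i=J$ and $t=T_0/4$. It fails with probability $O(N^{3/2}/T_0)$.

Next, for $i=J-1,\dots,0$, we take $H=H_{i+1}$ and $t=2^{-i/2}T_0/16$. These stages last at most $T_0/4$ in total. Stage $i$ fails with probability at most $C2^{-i/2}N^{3/2}/T_0+CN^{-10}$, and these bounds sum to $o(1)$.

Finally, over the remaining time, which is at least $T_0/2$, we use Lemma \ref{ordertime} with $H=H_0$ and $\delta=N^{-1/2}$. This fails with probability $O(\ell N^{3/2}/T_0)=o(1)$.

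If all stages succeed, $\osc(h_{T_0})$ is at most $2\sqrt N$ plus the oscillation of a flat solution. By \eqref{mean} the latter has expectation at most $C\sqrt N$, and Markov's inequality concludes the proof. \qed

\section{Coupling with equilibrium}\label{sec:coupling}

We use a standard consequence of Girsanov's theorem (see \cite{Leh}). If $(u_t)$ is a bounded adapted process in $\bbR^N$, then the law of $B+\int_0^\cdot u_s\dd s$ on $[0,T]$ has relative entropy at most $\frac12\bbE\int_0^T|u_s|^2\dd s$ with respect to the Wiener measure. Here $|\cdot|$ is the Euclidean norm. Let $\tilde h$ solve \eqref{height} with the additional drift $u$, and let $h$ be the solution with the same initial condition. By Pinsker's inequality, the laws of the two paths satisfy
\begin{equation}\label{girsanov}
\|\mathrm{Law}(\tilde h)-\mathrm{Law}(h)\|_{TV}\le\frac12\Big(\bbE\int_0^T|u_s|^2\dd s\Big)^{1/2}.
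\end{equation}

\subsection{A uniform push and the proof of Theorem \ref{second}}

\begin{lemma}\label{uniform}
For $h_0,h'_0\in\cH_\rho$ and $t>0$,
$$\|P^{h_0}_t-P^{h_0'}_t\|_{TV}\le\tfrac12\osc(h_0-h_0')\sqrt{N/t}.$$
\end{lemma}

\begin{proof}
Let $H:=\osc(h_0-h_0')$. After a vertical shift, $0\le h_0-h'_0\le H$. For $\gep>0$, let $\tilde h$ start from $h_0$ and have the additional drift
$$-(H/t)\min\big(1,(\tilde h_s(x)-h'_s(x))_+/\gep\big).$$
Both $h'_s$ and $h'_s+\gep+H(1-s/t)$ solve this modified equation on $[0,t]$. By comparison, $0\le\tilde h_t-h'_t\le\gep$. By \eqref{girsanov}, the law of $\nabla\tilde h_t$ is within $\frac12H\sqrt{N/t}$ of $P^{h_0}_t$. Let $\gep\to0$, and use that total variation is lower semicontinuous under weak convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Let $h$ start from a configuration allowed in the definition of $d$, and let $\zeta$ be stationary with slope $\rho$. By Proposition \ref{fluct} and Lemma \ref{equil}, both have oscillation at most $\ell\sqrt N$ at time $T_0$, with probability $1-o(1)$.

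From that time on, apply Lemma \ref{ordertime} to both, with the same $f^2$ and with
$$\delta=N^{-5/8},\qquad t=\tfrac13N^{7/4}\log N .$$
It fails with probability $O(\ell/\log N)=o(1)$. Otherwise $\osc(h_{T_0+t}-\zeta_{T_0+t})\le4N^{3/8}$. Lemma \ref{uniform}, used over a further time $t$, then gives
$$d(T_0+2t)\le o(1)+2N^{3/8}\sqrt{N/t}=o(1).\qedhere$$
\end{proof}

\subsection{Pushing along the corrected area}

From now on we work under the assumptions of Theorem \ref{main}, with slope $\rho$. For a trajectory $h$, define
$$Q_t(h):=\int_0^t|G(h_s)|^2\dd s .$$
When $h$ is a solution, this is the bracket of $\Phi(h_t)$. The trivial bound $|G|^2\ge1/N$ only gives $Q_t\ge t/N$. We need the following much stronger estimate, which is proved in Section \ref{sec:bracket}.

\begin{proposition}\label{bracket}
There is $c>0$ such that a stationary solution satisfies
$$\lim_{N\to\infty}\bbP\big[Q_{T_1}(\zeta)\ge cN(\log N)^{4/3}\big]=1 .$$
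\end{proposition}

\begin{proof}[Proof of Proposition \ref{couple}]
Fix $h_0$ with $\osc(h_0)\le\ell\sqrt N$. Let $\zeta$ be a stationary solution, placed vertically so that $\min(h_0-\zeta_0)=0$. Set
$$H:=2\ell\sqrt N,\qquad L:=5\ell\sqrt N,\qquad\gep:=(\log N)^{-1/6},\qquad\beta:=\gep/L .$$
When $\zeta$ satisfies \eqref{good}, we have the framing $\zeta_0\le h_0\le\zeta_0+H$.

\medskip

\noindent\emph{Step 1: the upper frame passes below the lower one.}
Let $k$ start from $\zeta_0+H$ and solve
$$\dd k_t(x)=F(\nabla k_t(x))\dd t+\dd B_x-\beta G_x(k_t)\ind_{\{t<\tau\}}\dd t ,$$
where $\tau$ is the minimum of $T_1$ and of the hitting time of $L$ by
$$Z_t:=\Phi(\zeta_t)+H-\Phi(k_t).$$
We have $Z_0=0$. By Lemma \ref{corrector}(iii), $Z_{t\wedge\tau}-\beta Q_{t\wedge\tau}(k)$ is a martingale. Optional stopping gives
\begin{equation}\label{budget}
\beta\,\bbE[Q_\tau(k)]\le L,\qquad\text{hence}\qquad\beta^2\,\bbE[Q_\tau(k)]\le\gep .
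\end{equation}
By \eqref{girsanov}, the law of the path $k$ is within $\sqrt\gep$ of that of $\zeta+H$. So, with probability $1-o(1)$, the process $k$ satisfies \eqref{good} up to time $T_1$, and $Q_{T_1}(k)\ge cN(\log N)^{4/3}$.

On the other hand, \eqref{budget} gives $\bbE[Q_\tau(k)]\le L^2/\gep\le CN(\log N)^{7/6}$. By Markov's inequality, $\tau<T_1$ with probability $1-o(1)$.

Let $\mathcal E$ be the event that $\tau<T_1$ and that $\zeta$ and $k$ satisfy \eqref{good} up to time $T_1$. It has probability $1-o(1)$. On $\mathcal E$ we have $\Phi(k_\tau)-\Phi(\zeta_\tau)=H-L$, so Lemma \ref{corrector}(i) gives
\begin{equation}\label{below}
\max(k_\tau-\zeta_\tau)\le H-L+\osc(k_\tau-\zeta_\tau)\le-\ell\sqrt N .
\end{equation}

\medskip

\noindent\emph{Step 2: transferring the push.}
Let $W(r):=1-e^{-\theta r_+}$. Let $\tilde h$ start from $h_0$ and solve
\begin{equation}\label{pushed}
\dd\tilde h_t(x)=F(\nabla\tilde h_t(x))\dd t+\dd B_x-\beta G_x(k_t)\,W\big(\tilde h_t(x)-\zeta_t(x)\big)\ind_{\{t<\tau\}}\dd t .
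\end{equation}
Since $0\le W\le1$, \eqref{girsanov} and \eqref{budget} show that the law of $\nabla\tilde h_{T_1}$ is within $\sqrt\gep$ of $P^{h_0}_{T_1}$.

Because $W(0)=0$, the process $\zeta$ also solves \eqref{pushed}. Thus $\tilde h\ge\zeta$ at all times. For an upper bound, recall \eqref{softplus} and set $U:=\zeta+\Lambda_*(k-\zeta)$. We have $\Lambda_*'=W\circ\Lambda_*$, and on $\mathcal E$ both $\zeta$ and $k$ are tame. Lemma \ref{compose} then gives, for $t<\tau$ and $w=\Lambda'_*(k-\zeta)$,
\begin{align*}
\partial_t(U-B)&=(1-w)F(\nabla\zeta)+wF(\nabla k)-\beta G(k)w\\
&\ge F(\nabla U)-\beta G(k)\,W(U-\zeta).
\end{align*}
So $U$ is a supersolution of \eqref{pushed}, and $U_0\ge\zeta_0+H\ge h_0$. By comparison and \eqref{below}, on $\mathcal E$,
$$0\le\tilde h_\tau-\zeta_\tau\le\Lambda_*(-\ell\sqrt N)\le\theta^{-1}e^{-\theta\ell\sqrt N}\le1/N .$$
After time $\tau$ both processes solve \eqref{height}, so these bounds still hold at time $T_1$.

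We finally run the dynamics for one more unit of time and apply Lemma \ref{uniform}. As $\nabla\zeta_{T_1}$ has law $\mu$, we get
$$\|P^{h_0}_{T_1+1}-\mu\|_{TV}\le\sqrt\gep+\bbP[\mathcal E^c]+N^{-1/2}=o(1),$$
uniformly in $h_0$.
\end{proof}

\section{The proof of Proposition \ref{bracket}}\label{sec:bracket}

In this section we write $T$ for $T_0$. By Proposition \ref{fluct} and Lemma \ref{equil}, we can fix $M$ such that $\mu[\osc\le M\sqrt N]\ge1/2$ and
\begin{equation}\label{defM}
\bbP\big[\osc(h_T)>M\sqrt N\big]\le\tfrac1{100}\qquad\text{whenever }\osc(h_0)\le2N^{3/2}.
\end{equation}

\subsection{Fluctuations over one block of time}

Consider the martingale increment
$$X(h_0):=\Phi(h_T)-\Phi(h_0)-vT .$$
Both $\Phi(h_T)-\Phi(h'_T)$ and $\Phi(h_0)-\Phi(h'_0)$ lie between the minimum and the maximum of $h_0-h'_0$. Hence
\begin{equation}\label{lip}
|X(h_0)-X(h'_0)|\le\osc(h_0-h'_0).
\end{equation}
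Moreover, by Lemma \ref{corrector}(ii),
\begin{equation}\label{Xmean}
-\osc(h_0)-C\sqrt N\le X(h_0)-\big(\av{h_T}-\av{h_0}-vT\big)\le\osc(h_T)+C\sqrt N .
\end{equation}

\begin{lemma}\label{block}
There is $c_1>0$ such that $\bbP[|X(h_0)|\ge\sqrt N]\ge c_1$ for all $h_0\in\cH_\rho$ with $\osc(h_0)\le M\sqrt N$.
\end{lemma}

\begin{proof}
Let $A\ge1$. Below, $K$ denotes constants which may depend on $M$ but not on $A$. By \eqref{lip}, it is enough to find, for each large $N$, \emph{one} initial condition with $\osc(h_0)\le2M\sqrt N$ and
\begin{equation}\label{goal}
\bbP\big[|X(h_0)|\ge(A/3-K)\sqrt N\big]\ge c(A)>0 ,
\end{equation}
and then to fix $A$ large. Let $f:=f^\rho$. If
$$\bbP\big[\av{f_T}\le vT-A\sqrt N/3\big]\ge\tfrac1{10},$$
then \eqref{defM} and \eqref{Xmean} give \eqref{goal} for $h_0=f_0$. We assume from now on that this probability is smaller than $1/10$.

\medskip

\noindent\emph{Step 1: a wave speeds up the interface.}
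Let $g$ be as in \eqref{cosine}. For $i=0,\dots,3$, let $g^i$ be the solution with $\hat g^i_0(x)=\hat g_0(x+\lfloor iN/4\rfloor)$. Since $\cos(\pi/4)>2/3$,
$$f_0+\tfrac23A\sqrt N\le\max_ig^i_0 .$$
When the $g^i$ are tame, three applications of Lemma \ref{compose} with $\Lambda_*$ show that $\theta^{-1}\log\sum_ie^{\theta g^i}$ is a supersolution. In that case
$$f_T+\tfrac23A\sqrt N\le\max_ig^i_T+\theta^{-1}\log4 .$$
With probability at least $4/5$, the $g^i$ are tame, they all satisfy $\osc(g^i_T)\le M\sqrt N$, and $\av{f_T}>vT-A\sqrt N/3$. On this event, $\av{g^i_T}\ge vT+(A/3-M-1)\sqrt N$ for some $i$. By rotation invariance,
$$\bbP\big[\av{g_T}\ge vT+(A/3-M-1)\sqrt N,\ \osc(g_T)\le M\sqrt N\big]\ge\tfrac15 .$$
Let $\mathcal W:=\{h\in\cH_\rho:\osc(h-g_0)\le M\sqrt N\}$. By the comparison principle, every $h_0\in\mathcal W$ satisfies
\begin{equation}\label{wave}
\bbP\big[\av{h_T}-\av{h_0}\ge vT+(A/3-K)\sqrt N,\ \osc(h_T)\le2M\sqrt N\big]\ge\tfrac15 .
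\end{equation}

\medskip

\noindent\emph{Step 2: waves occur at equilibrium.}
Membership in $\mathcal W$ depends only on the gradient, so we may view $\mathcal W$ as a subset of $\Omega$. Let $e:=\nabla g_0-\rho$, and let $\nu$ be the image of $\mu$ under $\eta\mapsto\eta+e$. Then $\nu(\mathcal W)\ge1/2$. Since $\sum_xe(x)=0$ and $\mu[F(\eta(x))]$ does not depend on $x$, the relative entropy of $\nu$ satisfies
$$\mathrm{Ent}(\nu|\mu)=\sum_x\mu\big[V(\eta(x)+e(x))-V(\eta(x))\big]\le\frac b2\sum_xe(x)^2\le CA^2 .$$
The inequality $\nu(\mathcal W)\log(1/\mu(\mathcal W))\le\mathrm{Ent}(\nu|\mu)+\log2$ gives $\mu(\mathcal W)\ge c(A)$.

\medskip

\noindent\emph{Step 3: time reversal.}
For a stationary solution,
$$\av{\zeta_T}-\av{\zeta_0}=S+\frac1N\sum_{x=1}^NB_x(T),\qquad S:=\frac1N\int_0^T\sum_{x=1}^NF(\nabla\zeta_t(x))\dd t .$$
The Brownian term has variance $T/N=o(N)$, so it is at most $\sqrt N$ in absolute value with probability $1-o(1)$. By \eqref{wave} and Step 2,
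$$\bbP\big[S\ge vT+(A/3-K)\sqrt N,\ \osc(\zeta_T)\le2M\sqrt N\big]\ge c(A).$$
The variable $S$ is invariant under time reversal and under reflection, and $\osc$ is invariant under reflection. By \eqref{reversal}, we may therefore replace $\zeta_T$ by $\zeta_0$ in this event. The lower bound in \eqref{Xmean} then yields
$$\bbP\big[X(\zeta_0)\ge(A/3-K)\sqrt N,\ \osc(\zeta_0)\le2M\sqrt N\big]\ge c(A).$$
Conditioning on $\zeta_0$ provides an initial condition for which \eqref{goal} holds.
\end{proof}

\subsection{Summing over blocks}

Stop the martingale $\Phi(h_t)-vt$ when its bracket reaches $c_1N/2$. Chebyshev's inequality gives
$$\bbP\big[|X(h_0)|\ge\sqrt N,\ Q_T(h)<c_1N/2\big]\le c_1/2 .$$
By Lemma \ref{block}, $Q_T(h)\ge c_1N/2$ with probability at least $c_1/2$ whenever $\osc(h_0)\le M\sqrt N$. Together with \eqref{defM} and the Markov property, this shows that
$$\bbP\big[Q_{2T}(h)\ge c_1N/2\big]\ge c_1/4\qquad\text{whenever }\osc(h_0)\le2N^{3/2}.$$

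Now consider the $n:=\lfloor T_1/(2T)\rfloor\sim\frac14(\log N)^{4/3}$ consecutive blocks of length $2T$ in $[0,T_1]$. Call a block \emph{good} if $Q(\zeta)$ increases by at least $c_1N/2$ during it, or if $\osc(\zeta)>2N^{3/2}$ at its start. Given the past, each block is good with probability at least $c_1/4$. So the number of good blocks dominates a binomial variable, and it is at least $c_1n/8$ with probability $1-o(1)$. On the event \eqref{good} the second alternative never occurs, and then $Q_{T_1}(\zeta)\ge c_1^2nN/16$. \qed

\appendix

\section{Equilibrium estimates: proofs of Lemmas \ref{equil} and \ref{current}}

\begin{proof}[Proof of Lemma \ref{equil}]
The measure $\mu_\sigma$ lives on a hyperplane, where its potential has Hessian at least $a$, and each coordinate has mean $\sigma$. By Gaussian concentration for uniformly log-concave measures \cite{Led}, for every interval $J$ of $\bbZ_N$ and every $r>0$,
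\begin{equation}\label{subg}
\mu_\sigma\Big[\Big|\sum_{x\in J}(\eta(x)-\sigma)\Big|\ge r\sqrt{\#J}\Big]\le2e^{-ar^2/2}.
\end{equation}
We use the dyadic decomposition of \cite[Section 4]{Lac}. Let $2^n\le N<2^{n+1}$. Every interval $\{1,\dots,y\}$ with $y\le N$ is a disjoint union of dyadic intervals, with at most one of each length $2^{n-m}$, $0\le m\le n$. There are at most $2^{m+1}$ dyadic intervals of length $2^{n-m}$. Apply \eqref{subg} to each of them with threshold $r(3/4)^m\sqrt N$. This gives
$$\mu_\sigma\big[\osc>8r\sqrt N\big]\le\sum_{m\ge0}2^{m+2}e^{-ar^2(9/8)^m/2}\le Ce^{-cr^2}\qquad(r\ge1),$$
and in particular the bound on the expectation.

A union bound now gives \eqref{good} at integer times, with probability at least $1-N^{-11}$ and with some constant $C'$ in place of $C_0$. With the same probability, after enlarging $C'$, no $B_x$ moves by more than $C'\sqrt{\log N}$ within any of the unit intervals between these times.

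The drift of $\nabla\zeta(x)$ and that of $\zeta(x)-\zeta(y)$ are bounded by $2b\max|\nabla\zeta-\sigma|$. Gronwall's lemma on each unit interval thus bounds $\max|\nabla\zeta_t-\sigma|$, and then the variation of $\osc(\zeta_t)$, by $C\sqrt{\log N}$. No constant depends on $\sigma$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{current}]
Fix $\sigma$ and let $\lambda=\lambda(\sigma)$. Let $q$ be the probability density proportional to $e^{\lambda u-V(u)}$, and let $\kappa_2,\kappa_3$ be its second and third cumulants. Differentiating the inverse function gives $\lambda''(\sigma)=-\kappa_3/\kappa_2^3$.

Let $q_N$ be the $N$-fold convolution of $q$. Since $q'=(\lambda-F)q$, we have for every $\sigma'$
$$\mu_{\sigma'}[F(\eta(0))]=\lambda-(\log q_N)'(N\sigma').$$
Hence $v''(\sigma)=-(2p-1)N^2(\log q_N)'''(N\sigma)$.

Let $\varphi$ be the characteristic function of the centred version of $q$. It satisfies $|\varphi(\xi)|\le C/|\xi|$, because $q'$ is integrable. By Fourier inversion,
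$$q_N^{(m)}(N\sigma)=\frac1{2\pi}\int(-i\xi)^m\varphi(\xi)^N\dd\xi .$$
As in the local limit theorem \cite[Chapter VII]{Pet}, we have
$$\varphi\big(z/\sqrt{\kappa_2N}\big)^N=e^{-z^2/2}\Big(1-\frac{i\kappa_3z^3}{6\kappa_2^{3/2}\sqrt N}\Big)+O(1/N)$$
in $L^1((1+|z|^3)\dd z)$, locally uniformly in $\sigma$. At the point $N\sigma$ this gives
$$\frac{q_N'}{q_N}=\frac{-\kappa_3+o(1)}{2\kappa_2^2N},\qquad\frac{q_N''}{q_N}=\frac{-1+o(1)}{\kappa_2N},\qquad\frac{q_N'''}{q_N}=\frac{5\kappa_3+o(1)}{2\kappa_2^3N^2}.$$
Therefore $N^2(\log q_N)'''(N\sigma)\to(\frac52-\frac32)\kappa_3/\kappa_2^3=-\lambda''(\sigma)$, which is the first claim.

For the second claim, set $R(u):=F(u)-\lambda-(u-\sigma)/\kappa_2$. Integration by parts shows that $R$ is orthogonal to affine functions in $L^2(q)$, and that
$$\int R(u)(u-\sigma)^2q(u)\dd u=-\kappa_3/\kappa_2 .$$
If $V'''>0$, then $R$ is strictly convex. Being orthogonal to affine functions, it changes sign exactly twice, at points $u_1<u_2$, and it is negative between them. So
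$$-\kappa_3/\kappa_2=\int R(u)(u-u_1)(u-u_2)q(u)\dd u>0 ,$$
and $\lambda''(\sigma)>0$.
\end{proof}

\end{document}
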